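\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\def\zz{{\bf Z}}
\def\ff{{\bf F}}
\def\qq{{\bf Q}}
\def\co{\colon\thinspace}
\def\hr{h^r_{\mathrm{top}}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The nonorientable ribbon genus]{The topological nonorientable ribbon genus of knots is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a knot $K \subset S^3$ bounds a locally flat, {\it homotopy ribbon}, nonorientable surface $F \subset B^4$ with $\beta_1(F) \le 3$. The same is true with any larger integer in place of $3$. The obstruction uses signatures of Casson-Gordon type to force every such surface to reproduce certain finite solvable quotients of a prescribed group. The surfaces are built by topological surgery, and the group is designed to carry out the computations of a Turing machine.
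\end{abstract}

\maketitle

Fifty years of work have produced many obstructions to a knot bounding a nonorientable surface of given Betti number in the 4--ball. The first were found by Viro~\cite{viro}, Yasuhara~\cite{yasuhara} and Murakami-Yasuhara~\cite{my}. Gilmer and Livingston~\cite{gl} used Casson-Gordon invariants~\cite{cg} to find knots for which every nonorientable ribbon surface has large Betti number, and they observed that their argument applies to homotopy ribbon surfaces in the topological category. For smooth surfaces the ribbon hypothesis was removed by Batson~\cite{batson}; see also~\cite{oss}. On the constructive side there are now computer searches for surfaces~\cite{ls}.

One would like to know whether such methods can ever be complete. It is not known whether sliceness or ribbonness of a knot is decidable~\cite{manolescu}, and we have found no result in the literature showing that any version of the 4--genus of knots in $S^3$ is uncomputable. We prove such a result for the invariant to which Gilmer and Livingston applied Casson-Gordon theory.

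A connected locally flat surface $F \subset B^4$ with boundary a knot $K$ is {\it homotopy ribbon} if $\pi_1(S^3 - K) \to \pi_1(B^4 - F)$ is onto. Let $\hr(K)$ be the least first Betti number of a nonorientable homotopy ribbon surface with boundary $K$.

\vskip.1in
\noindent{\bf Theorem A.}
{\it Fix $h \ge 3$. There is no algorithm that takes a diagram of a knot $K$ and decides whether $\hr(K) \le h$.}
\vskip.1in

In particular, for every computable lower bound $f$ for $\hr$ there is a knot with $f(K) \le 3 < \hr(K)$.

The proof has a topological part and an algebraic part. An {\it involutory presentation of excess $b$} has generators $t_0, \dots, t_r$, the relations $t_i^2 = 1$, and $r+b$ further relations of the form $t_i = v t_j v^{-1}$. We require the graph with an edge from $i$ to $j$ for each further relation to be connected. We write $\Gamma$ for the group presented and $\pi \subset \Gamma$ for the index two subgroup of words of even length. An {\it $m$--group} is a finite solvable group whose order divides a power of $m$. An element of a group {\it survives in an $m$--group} if it has nontrivial image under some homomorphism to an $m$--group.

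\vskip.1in
\noindent{\bf Theorem B.}
{\it Fix an involutory presentation of excess $b$ and an odd integer $m>1$. From a word $\eta$ of even length one can compute a knot $K(\eta)$ with the following properties.
\begin{enumerate}
\item If $\eta = 1$ in $\pi$, then $\hr(K(\eta)) = b+1$.
\item If $\eta \in \pi$ survives in an $m$--group, then $\hr(K(\eta)) > b+1$.
\end{enumerate}}
\vskip.1in

Two disjoint sets are {\it recursively inseparable} if no recursive set contains the first and misses the second.

\vskip.1in
\noindent{\bf Theorem C.}
{\it There are an involutory presentation of excess $2$ and an odd integer $m>1$ for which the words that are trivial in $\pi$ are recursively inseparable from the words representing elements of $\pi$ that survive in an $m$--group.}
\vskip.1in

Theorem A does not settle the corresponding questions for smooth surfaces, for arbitrary locally flat surfaces, or for Mobius bands and punctured Klein bottles. Our surfaces come from topological surgery, our obstruction needs the surjectivity on fundamental groups, and our presentation has excess $2$.

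\vskip.1in
\noindent{\bf Outline}
Section~\ref{modelsection} realizes $\Gamma$ as the group of a smooth ribbon surface $F$, chosen so that all finite covers of its 2--fold branched cover have vanishing intersection form modulo each prime dividing $m$. Section~\ref{sigsection} reviews signatures of finite covers. In Section~\ref{knotsection} we obtain $K(\eta)$ by infecting $\partial F$, and we construct a surface for it when $\eta = 1$.

The obstruction is in Section~\ref{obssection}. Given a competing surface for $K(\eta)$, we climb a tower of abelian covers of its branched cover. At each stage, signatures show that the first homology is no larger than it is for $F$, and the vanishing of the intersection form shows that it is no smaller. This proves Theorem B.

Section~\ref{wordsection} shows how to deduce many relations from the invariance of a single word under an automorphism. Theorems C and A follow in Section~\ref{finalsection}. The appendix supplies the undecidable problem with which we start.

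\vskip.1in
\noindent{\bf Earlier work}
Our estimate on the Betti numbers of covers follows the one in~\cite{gl}. Infection by a knot whose signatures exceed the Cheeger-Gromov bound is due to Cochran-Teichner~\cite{ct}, and signature defects of towers of abelian covers were studied by Cha~\cite{cha1}. The surgery argument is that of Cochran-Friedl-Teichner~\cite{cft}, which Powell~\cite{powell} extended to surfaces of higher genus.

On the algebraic side we use Mihailova's subgroup of a direct product~\cite{mihailova}. Symmetries were recently used to recover many relators from one word by Ren~\cite{ren} and by MacManus-Vankov~\cite{mv}, in their constructions of universal groups with three and two relators. Our problem requires a presentation of a different shape and control of finite solvable quotients, so we give a separate construction.

\section{Ribbon surfaces with degenerate intersection forms}\label{modelsection}

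As in~\cite{gl}, $M(K)$ and $W(F)$ denote the 2--fold covers of $S^3$ and $B^4$ branched over $K$ and $F$. We have $\chi(W(F)) = 2 - \chi(F) = 1 + \beta_1(F)$. If $F$ is homotopy ribbon, then $\pi_1(M(K)) \to \pi_1(W(F))$ is onto. Each connected finite cover of $W(F)$ then satisfies the hypothesis of the following lemma.

\begin{lemma}\label{countlemma}
Let $V$ be a compact connected oriented 4--manifold with connected boundary, and suppose that $\pi_1(\partial V) \to \pi_1(V)$ is onto. Take homology with coefficients in a field, and let $\rank(V)$ be the rank of the intersection form over that field. Then $\beta_2(V) = \chi(V) - 1 + \beta_1(V)$ and
$$\beta_1(\partial V) = 2\beta_1(V) + \chi(V) - 1 - \rank(V).$$
\end{lemma}

\begin{proof}
Since $H_1(V, \partial V) = 0$, duality gives $\beta_3(V) = 0$, which is the first formula. The second follows from the exact sequence
$$H_2(V) \to H_2(V, \partial V) \to H_1(\partial V) \to H_1(V) \to 0,$$
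whose first map has rank equal to $\rank(V)$.
\end{proof}

Until the end of Section~\ref{obssection}, fix an involutory presentation of $\Gamma$ of excess $b$ and an odd integer $m>1$.

\begin{theorem}\label{modelthm}
There is a smooth nonorientable ribbon surface $F \subset B^4$, with boundary a knot, such that:
\begin{enumerate}
\item $\beta_1(F) = b+1$;
\item $\pi_1(B^4 - F) \cong \Gamma$, with the $t_i$ as meridians, so that $\pi_1(W(F)) \cong \pi$;
\item for each prime $p$ dividing $m$ and each finite cover $\widehat W$ of $W(F)$, the intersection form on $H_2(\widehat W, \ff_p)$ is zero.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct a surface $F_k$ for each odd integer $k$, and show that the intersection forms depend linearly on $k$.

Choose $r+1$ disjoint disks in a plane $\Pi \subset S^3$. Their boundary is an unlink $U$, whose meridians we call $t_0, \dots, t_r$. Let $\Pi_0$ be the part of $\Pi$ outside the disks. We attach bands that lie flat in $\Pi_0$, except inside twist boxes of three kinds:
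\begin{itemize}
\item[(a)] one band receives $k$ half twists;
\item[(b)] two parallel bands together receive $k$ half twists;
\item[(c)] a band and a parallel arc of $U$ together receive $2k$ half twists, the arc of $U$ serving as the axis.
\end{itemize}
For each relation $t_i = v t_j v^{-1}$, run a band from the $i$th disk to the $j$th, passing through a box of type (c) for each letter of $v$. Use boxes of type (b) wherever bands must cross. Add one short band with adjacent feet on the $0$th disk and a single box of type (a).

The abstract surface is connected, has first Betti number $b+1$, and does not depend on the odd integer $k$. If its boundary is disconnected, some band has its two sides on different boundary components. This is not the short band. Inserting a box of type (a) in it joins the two components, so we may assume that the boundary is connected.

Let $F_k$ be the ribbon surface with these disks as minima and these bands as saddles. The short band imposes the relation $t_0 = t_0^{-1}$. Each other band imposes $t_i = v' t_j^{\pm 1} v'^{-1}$, where $v'$ is $v$ with each letter raised to the power $\pm k$. Since the graph of the presentation is connected, every $t_i$ is an involution. Thus each $F_k$ satisfies (1) and (2).

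Let $W_0 = \natural^r S^1 \times B^3$ be the 2--fold cover of $B^4$ branched over the disks. Then $W(F_k)$ is obtained from $W_0$ by adding 2--handles along the preimages of the cores of the bands, framed by the preimages of the bands~\cite[Chapter 6]{gs}. Every box lifts to one or two boxes containing $k$ half twists. In particular, the homotopy classes of the attaching curves do not depend on $k$.

Fix a finite index subgroup of $\pi$. It determines a cover $\widehat W_0$ of $W_0$, and covers $\widehat W_k$ of $W(F_k)$ obtained from $\widehat W_0$ by adding 2--handles along framed links $L_k \subset \partial \widehat W_0$. These links agree outside the lifted boxes, which identifies their components. The group $H_2(\widehat W_k, \ff_p)$ consists of the $\ff_p$--linear combinations of components that vanish in $H_1(\partial \widehat W_0, \ff_p) = H_1(\widehat W_0, \ff_p)$. It is therefore the same for all $k$. Up to a fixed sign, the intersection number of two classes $c$ and $c'$ is their $\ff_p$--valued linking number $\lambda_k(c,c')$, computed using the framings.

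Passing from $L_k$ to $L_{k+2}$ inserts a full twist in each lifted box. Such a twist changes the linking number, up to a sign depending only on the box, by the product of the algebraic numbers of strands of $c$ and of $c'$ through it. Hence $\lambda_{k+2} - \lambda_k$ does not depend on $k$.

Now consider the reflection of $S^3$ in $\Pi$. With a base point in $\Pi_0$, it sends each $t_i$ to $t_i^{-1}$, so it induces the identity on the quotient of $\pi_1(S^3 - U)$ by the squares of the meridians. It therefore lifts to an orientation reversing diffeomorphism of $\partial \widehat W_0$ that fixes the preimage of $\Pi_0$ pointwise. This lift carries each oriented framed component of $L_k$ to the corresponding component of $L_{-k}$. Hence $\lambda_{-k} = -\lambda_k$.

It follows that $\lambda_{k+2} - \lambda_k = \lambda_1 - \lambda_{-1} = 2\lambda_1$, and so $\lambda_k = k\lambda_1$. The surface $F = F_m$ satisfies (3).
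\end{proof}

\section{Signatures of finite covers}\label{sigsection}

Let $M$ be a closed oriented 3--manifold and let $\phi \co \pi_1(M) \to G$ be a homomorphism to a finite group. For some $n>0$, the union of $n$ copies of $M$ bounds an oriented 4--manifold $V$ over which $\phi$ extends. If $\widetilde V$ is the associated $G$--cover, set
$$\rho(M, \phi) = \frac1n \left( \frac{\Sign(\widetilde V)}{|G|} - \Sign(V) \right).$$
Signature is multiplicative in finite covers of closed topological 4--manifolds, so any topological $V$ may be used. This is the von Neumann $\rho$--invariant for a finite group; when $G$ is cyclic it is an average of Casson-Gordon invariants. We need the following bound of Cheeger and Gromov~\cite{chg}, for which a topological proof is given in~\cite{cha2}.

\begin{theorem}[Cheeger-Gromov]\label{chgthm}
For each $M$ there is a constant $C(M)$ such that $|\rho(M,\phi)| \le C(M)$ for all $G$ and $\phi$.
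\end{theorem}

Let $J$ be a knot, with exterior $E(J)$ and $0$--surgery $S^3_0(J)$. To {\it infect} $M$ by $J$ along disjoint framed curves $\delta_i$, replace a neighborhood of each $\delta_i$ by a positively oriented copy of $E(J)$, matching the longitude of $J$ with the meridian of $\delta_i$ and the meridian of $J$ with the longitude of $\delta_i$. Call the result $M'$. Collapsing each $E(J)$ to a solid torus gives a map $\kappa \co M' \to M$. The homomorphism $\kappa_*$ on fundamental groups is onto, and its kernel is normally generated by the commutator subgroups of the copies of $\pi_1(E(J))$.

For a prime $p$, let $\bar\sigma_p(J) = \frac1p \sum_{a=1}^{p-1} \sigma_J(e^{2\pi i a/p})$, where $\sigma_J$ is the Levine-Tristram signature function. The next lemma is standard; compare~\cite[Lemma 2.3]{chl} and~\cite{co}.

\begin{lemma}\label{infectlemma}
Suppose that $e$ of the elements $\phi(\delta_i)$ have order $p$ and the others are trivial. Then
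$$\rho(M', \phi\kappa_*) = \rho(M, \phi) \pm e\, \bar\sigma_p(J).$$
The $G$--covers of $M'$ and $M$ have the same rational homology, and if $e=0$ they have the same integral homology.
\end{lemma}

\begin{proof}
For each $i$, glue a copy of $S^3_0(J) \times I$ to $M \times I$, identifying the surgery solid torus with the neighborhood of $\delta_i$. This gives a cobordism, over $G$, between $M'$ and the union of $M$ with the copies of $S^3_0(J)$. The preimage of the surgery solid torus is rationally essential in each cyclic cover of $S^3_0(J)$. By Mayer-Vietoris, the rational second homology of the cobordism, and of its $G$--cover, comes from the boundary. Both signatures thus vanish. A copy of $S^3_0(J)$ contributes $0$ if $\phi(\delta_i) = 1$, and otherwise contributes $\bar\sigma_p(J)$, up to a sign fixed by convention.

The last statement follows from Mayer-Vietoris, since $E(J)$ is a homology solid torus and its $p$--fold cyclic cover is a rational homology solid torus.
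\end{proof}

For an odd prime $p$, at least half of the $p$th roots of unity lie on the arc where the trefoil has signature $\pm 2$. Thus a connected sum $J$ of $n$ right-handed trefoils has $|\bar\sigma_p(J)| \ge n$.

\section{The knots $K(\eta)$}\label{knotsection}

Let $F$ be given by Theorem~\ref{modelthm}, and put $R = \partial F$, $M = M(R)$ and $W = W(F)$. Suppose that $\pi_1(M)$ is generated by $r_0$ elements. Fix a connected sum $J$ of an even number of trefoils, large enough that
\begin{equation}\label{choice}
|\bar\sigma_p(J)| > C(M) + 2b + 3 + r_0
\end{equation}
for all odd primes $p$. Note that $\Arf(J) = 0$.

The group $\Gamma$ is finitely presented, so the kernel of the surjection $\pi_1(S^3 - R) \to \Gamma$ has finitely many normal generators $\gamma_1, \dots, \gamma_c$. Fix also a preimage of each $t_i$. Given a word $\eta$ of even length, let $\gamma_0 \in \pi_1(S^3 - R)$ be the same word in these preimages.

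Represent $\gamma_0, \dots, \gamma_c$ by disjoint curves in $S^3 - R$, and change crossings among these curves until they form an unlink in $S^3$. Infecting $S^3$ by $J$ along this $0$--framed unlink gives $S^3$ again. We define $K(\eta)$ to be the image of $R$. All the data other than $\eta$ are fixed in advance, so a diagram of $K(\eta)$ can be computed from $\eta$.

We use the following theorem of Freedman and Quinn~\cite[Theorem 6.1]{fq}, which has no hypothesis on the fundamental group.

\begin{theorem}[Freedman-Quinn]\label{fqthm}
Let $X$ be a compact 4--manifold containing $2n$ framed immersed spheres whose self-intersection numbers vanish and whose intersection matrix over $\zz[\pi_1(X)]$ is the standard hyperbolic one. Suppose that every loop in the union of the spheres is null-homotopic in $X$. Then $X$ is $s$--cobordant, relative to its boundary, to a manifold of the form $X'' \mathop{\#} n(S^2 \times S^2)$.
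\end{theorem}

The next result is proved as in~\cite{cft, powell}. We include the argument in order to keep track of the fundamental group.

\begin{theorem}\label{upperthm}
If $\eta = 1$ in $\pi$, then $K(\eta)$ bounds a homotopy ribbon surface homeomorphic to $F$.
\end{theorem}

\begin{proof}
Since $\Arf(J) = 0$, the manifold $S^3_0(J)$ bounds a spin 4--manifold $V$ over $S^1$. After surgery on circles, $\pi_1(V)$ is infinite cyclic, generated by the meridian of $J$. The integral intersection form of $V$ is then even and unimodular. After connected sum with copies of the $\pm E_8$--manifold, it is hyperbolic. Since $H_2(\zz) = 0$, a hyperbolic basis is represented by immersed spheres. By adding kinks we make the signed number of double points of each sphere zero; its normal bundle is then trivial.

Let $X$ be the exterior of $F$. Form $X'$ by attaching a copy of $V$ along a neighborhood of each $\gamma_i$ in $\partial X$, using the surgery solid torus. Then $\partial X'$ is the result of infecting $\partial X$, and $\pi_1(X') = \Gamma$. Every $\gamma_i$ is trivial in $\Gamma$, so every loop in a copy of $V$ is null-homotopic in $X'$. The spheres therefore satisfy the hypotheses of Theorem~\ref{fqthm} in $X'$. We obtain $X''$ with $\partial X'' = \partial X'$, $\pi_1(X'') = \Gamma$ and $\chi(X'') = \chi(X)$.

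Glue the tubular neighborhood of $F$ back to $X''$. The result has boundary $S^3$ and Euler characteristic one, and it is simply connected because $\Gamma$ is normally generated by a meridian. By Freedman's theorem it is homeomorphic to $B^4$. It contains a locally flat copy of $F$ with boundary $K(\eta)$. This surface is homotopy ribbon, since the fundamental group of the complement of $R \cup \gamma_0 \cup \dots \cup \gamma_c$ already maps onto $\Gamma$.
\end{proof}

\section{Obstructions from solvable covers}\label{obssection}

Suppose that $K(\eta)$ bounds a homotopy ribbon surface $F'$ with $\beta_1(F') \le b+1$. Put $M' = M(K(\eta))$ and $W' = W(F')$. Each $\gamma_i$ has even linking number with $R$, so it has two lifts to $M$, and $M'$ is the result of infecting $M$ by $J$ along all these lifts. There are surjections
$$\pi_1(M') \to \pi_1(M) \to \pi_1(W) = \pi \qquad \text{and} \qquad \pi_1(M') \to \pi_1(W').$$

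Let $Z \subset \pi_1(M')$ be the normal closure of all the copies of $\pi_1(E(J))$. The kernel of $\pi_1(M) \to \pi$ is normally generated by the lifts of $\gamma_1, \dots, \gamma_c$. Hence $Z$ contains the kernel of $\pi_1(M') \to \pi$. The image of $Z$ in $\pi$ contains $\eta$.

Call a normal subgroup $A \subset \pi_1(M')$ of finite index {\it shared} if it contains both $Z$ and the kernel of $\pi_1(M') \to \pi_1(W')$. For example, $\pi_1(M')$ itself is shared. A shared subgroup determines connected covers $\widehat W$ of $W$ and $\widehat W'$ of $W'$, of the same degree, and it maps onto the fundamental group of each.

\begin{lemma}\label{steplemma}
Let $A$ be shared and let $p$ be a prime dividing $m$. Then the surjections $A \to H_1(\widehat W, \ff_p)$ and $A \to H_1(\widehat W', \ff_p)$ have the same kernel, and this kernel is shared. Moreover, $\beta_1(F') = b+1$.
\end{lemma}

\begin{proof}
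Call the two kernels $A_1$ and $A_1'$. They are normal in $\pi_1(M')$. Let $G = \pi_1(M')/A_1'$, a finite quotient of $\pi_1(W')$.

We first show that $Z \subset A_1'$. Each copy of $\pi_1(E(J))$ lies in $A$, so its image in $G$ lies in the elementary abelian $p$--group $A/A_1'$. The quotient map to $G$ thus has the form $\phi\kappa_*$, with $\phi$ as in Lemma~\ref{infectlemma}. We must show that $e = 0$.

Let $\widetilde W'$ be the $G$--cover of $W'$, and use rational coefficients. By Lemma~\ref{infectlemma}, $\partial \widetilde W'$ has the same first Betti number as the $G$--cover of $M$. Therefore
$$\beta_1(\widetilde W') \le \beta_1(\partial \widetilde W') \le r_0 |G|.$$
Lemma~\ref{countlemma} gives $\beta_2(\widetilde W') \le (b + 2 + r_0)|G|$. It also gives $\beta_2(W') \le b+1$, as $M'$ is a rational homology sphere. Computing with $W'$, we find
$$|\rho(M', \phi\kappa_*)| \le 2b + 3 + r_0.$$
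By Theorem~\ref{chgthm} and Lemma~\ref{infectlemma}, $e\,|\bar\sigma_p(J)| \le C(M) + 2b + 3 + r_0$. By~\eqref{choice}, $e = 0$.

Thus $A_1'$ is shared. In particular it contains the kernel of $\pi_1(M') \to \pi$. The map $A \to H_1(\widehat W', \ff_p)$ therefore factors through $\pi_1(\widehat W)$, and hence through $H_1(\widehat W, \ff_p)$. With coefficients in $\ff_p$ from now on, we have
\begin{equation}\label{oneway}
A_1 \subset A_1' \qquad \text{and} \qquad \beta_1(\widehat W') \le \beta_1(\widehat W).
\end{equation}

Since $Z \subset A$, Lemma~\ref{infectlemma} shows that $\partial \widehat W$ and $\partial \widehat W'$ have the same homology. By Theorem~\ref{modelthm}, $\rank(\widehat W) = 0$. If $d$ is the degree of the covers, Lemma~\ref{countlemma} now gives
$$2\beta_1(\widehat W) + d(b+2) = 2\beta_1(\widehat W') + d(\beta_1(F') + 1) - \rank(\widehat W').$$
In view of~\eqref{oneway} and the assumption $\beta_1(F') \le b+1$, this forces $\beta_1(F') = b+1$ and $\beta_1(\widehat W') = \beta_1(\widehat W)$. Hence $A_1 = A_1'$.
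\end{proof}

\begin{proof}[Proof of Theorem B]
The last assertion of Lemma~\ref{steplemma} shows that $\hr(K(\eta)) \ge b+1$ for every $\eta$. Together with Theorem~\ref{upperthm}, this proves (1).

For (2), suppose that $F'$ exists as above, and consider a homomorphism from $\pi$ to an $m$--group $G$. Choose a series $G = G_0 \supset G_1 \supset \dots \supset G_n = 1$ in which each $G_{i+1}$ is normal in $G_i$, of prime index $p_i$ dividing $m$. If a shared subgroup $A$ maps into $G_i$, then the map $A \to G_i/G_{i+1}$ factors through $H_1(\widehat W, \ff_{p_i})$. Lemma~\ref{steplemma} then supplies a shared subgroup that maps into $G_{i+1}$. By induction, some shared subgroup has trivial image in $G$. It contains $Z$, so $\eta$ has trivial image in $G$.
\end{proof}

\section{Many relations from one word}\label{wordsection}

Fix a finitely presented group $H = \langle a_1, \dots, a_k \mid r_1, \dots, r_l \rangle$ with $k, l \ge 1$, and put $\nu = k+l$. Our convention is $[x,y] = xyx^{-1}y^{-1}$. In this section the {\it letters} are the symbols
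$$x_1, \dots, x_{2k},\ y_1, \dots, y_{2k},\ d_1, \dots, d_\nu,$$
in this order.

Assign distinct odd primes $q(g)$ to the letters $g$, with the largest less than twice the smallest; the prime number theorem permits this. Let $N$ be their product, and put $o(g) = 2^{q(g)} - 1$. Every prime factor of $o(g)$ is congruent to $1$ modulo $2q(g)$, so $o(g)$ is relatively prime to $N$. Set
$$m = 3N \prod_g o(g).$$

Let $P$ be the free product of the cyclic groups $\langle g \rangle$ of order $o(g)$. Let $\theta$ be the automorphism of $P$ that squares every letter, and let $\theta_g$ square $g$ and fix the other letters. The order of $\theta_g$ is $q(g)$. By the Chinese remainder theorem, $\theta$ has order $N$ and {\it each $\theta_g$ is a power of $\theta$}.

\subsection{The word $w$}
For $1 \le i \le k$, let $u_i = [x_{2i-1}, x_{2i}]$ and $v_i = [y_{2i-1}, y_{2i}]$. For a word $\omega$ in the $a_i$, write $\omega(u)$ for the result of substituting $u_i$ for $a_i$, and similarly for other substitutions. Define
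$$\ell_i = u_i v_i \quad (1 \le i \le k), \qquad \ell_{k+j} = r_j(u) \quad (1 \le j \le l).$$
These are modeled on the generators of Mihailova's subgroup~\cite{mihailova}. We will produce an element that commutes with all of them. Put
$$z_0 = 1, \qquad z_j = z_{j-1} d_j z_{j-1}^{-1}, \qquad f_j = x_1 \cdots x_{2j}\, y_1 \cdots y_{2j},$$
with $f_0 = 1$. To each letter $g$ associate a word $B(g)$ in the preceding letters:
\begin{align*}
B(x_i) &= 1, & B(d_j) &= f_{j-1}\, z_{j-1}^{-1} \ell_j z_{j-1} \quad (j \le k),\\
B(y_i) &= x_1 \cdots x_{2k}, & B(d_j) &= f_k\, z_{j-1}^{-1} \ell_j z_{j-1} \ell_j^{-1} \quad (j > k).
\end{align*}
Let $w = \prod_g [g, B(g)]$, the product being taken in the order of the letters. Let $Q$ be the quotient of $P$ by the normal closure of all the elements $\theta^n([g, B(g)])$. Then $\theta$ acts on $Q$, and $w = 1$ in $Q$.

\begin{lemma}\label{peellemma}
Let $P'$ be the quotient of $P$ by a $\theta$--invariant normal subgroup. If $\theta(w) = w$ in $P'$, then $P \to P'$ factors through $Q$.
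\end{lemma}

\begin{proof}
Each $\theta_g$ acts on $P'$ and fixes $w$. Let $g$ be the last letter. Then $\theta_g$ fixes $B(g)$ and all the factors of $w$ but the last. Thus $[g^2, B(g)] = [g, B(g)]$ in $P'$, which says that $g$ commutes with $B(g)$. The last factor of $w$ may now be deleted, and the argument repeated with the preceding letter.
\end{proof}

\subsection{Computing in $Q$}
For a word $\omega$ in the $a_i$, define
$$\eta(\omega) = [z_\nu, \omega(u)].$$

\begin{lemma}\label{yeslemma}
If $\omega = 1$ in $H$, then $\eta(\omega) = 1$ in $Q$.
\end{lemma}

\begin{proof}
We work in $Q$ and use the following observation. Let $g, g_1, \dots, g_n$ be distinct letters, and let $c$ be fixed by each $\theta_{g_i}$. If $g$ commutes with $g_1 \cdots g_n c$, then it commutes with each $g_i$ and with $c$. Indeed, applying $\theta_{g_1}$ shows that $g$ commutes with $g_1^2 g_2 \cdots g_n c$, and so with $g_1$ and with $g_2 \cdots g_n c$; now use induction.

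Applied to $B(y_i)$, this shows that every $x$--letter commutes with every $y$--letter. In particular $\omega'(\ell) = \omega'(u)\omega'(v)$ for every word $\omega'$ in the $a_i$, where $\omega'(\ell)$ means $\omega'(\ell_1, \dots, \ell_k)$.

We claim that $z_j$ commutes with $\ell_1, \dots, \ell_j$. Assume this for $z = z_{j-1}$. Since $z_j = z d_j z^{-1}$, it is enough to show that $d_j$ commutes with $\ell_1, \dots, \ell_{j-1}$ and with $z^{-1} \ell_j z$.

If $j \le k$, then $c = z^{-1} \ell_j z$ involves none of the letters of $f_{j-1}$. By the observation, $d_j$ commutes with $c$ and with those letters. They include all the letters of $\ell_1, \dots, \ell_{j-1}$.

If $j > k$, write $\ell_j = r(u)$ and let $c = z^{-1} \ell_j z \ell_j^{-1}$. This word has no $y$--letters. If $g$ is an $x$--letter, then
$$\ell_j^{-1}\, \theta_g(\ell_j) = r(\ell)^{-1}\, \theta_g(r(\ell)).$$
By induction $z$ commutes with $r(\ell)$. Since $\theta_g$ fixes $z$, it commutes with $\theta_g(r(\ell))$ as well. Thus $\ell_j$ and $\theta_g(\ell_j)$ conjugate $z$ to the same element, and $\theta_g(c) = c$. By the observation, $d_j$ commutes with all the $x$--letters and $y$--letters and with $c$. It therefore commutes with every $\ell_i$ and with $c\ell_j = z^{-1}\ell_j z$. This proves the claim.

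If $\omega = 1$ in $H$, then $\omega(u)$ is a product of elements of the form
$$\omega'(u)\, r_j(u)^{\pm 1}\, \omega'(u)^{-1} = \omega'(\ell)\, \ell_{k+j}^{\pm 1}\, \omega'(\ell)^{-1}.$$
Each of these commutes with $z_\nu$.
\end{proof}

\begin{lemma}\label{nolemma}
If $\omega \in H$ survives in a finite $3$--group, then $\eta(\omega) \in Q$ survives in an $m$--group.
\end{lemma}

\begin{proof}
Let $\phi \co H \to \bar H$ be a homomorphism to a finite $3$--group with $\phi(\omega) \ne 1$. Let $X, Y \subset P$ be generated by the $x$--letters and the $y$--letters. Their commutator subgroups $X'$ and $Y'$ have finite index.

The commutator subgroup of $\langle x_{2i-1} \rangle * \langle x_{2i} \rangle$ is free on the nontrivial commutators $[x_{2i-1}^a, x_{2i}^{a'}]$. By the Kurosh subgroup theorem, the free product of these $k$ commutator subgroups is a free factor of $X'$. Hence there is a homomorphism $\alpha \co X' \to \bar H$ with $\alpha(\theta^n(u_i)) = \phi(a_i)$ for all $n$ and $i$. Likewise there is $\alpha' \co Y' \to \bar H$ with $\alpha'(\theta^n(v_i)) = \phi(a_i)$. Put
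$$L = \{ (x,y) \in X' \times Y' \mid \alpha(x) = \alpha'(y) \} \subset X \times Y.$$
Every $\theta^n(\ell_j)$ represents an element of $L$, while $\omega(u)$ does not.

Let $\Omega$ be the finite set of left cosets of $L$ in $X \times Y$, and let $T$ be the group of permutations of $\Omega$ induced by $X \times Y$. The conjugates of $\ker\alpha \times \ker\alpha'$ are normal subgroups of $3$--power index in $X' \times Y'$, and their intersection acts trivially on $\Omega$. Thus $X' \times Y'$ maps to a normal $3$--subgroup of $T$, and $T$ is an $m$--group.

Let $D = \langle d_2 \rangle \times \dots \times \langle d_\nu \rangle$, and let $V$ be the free $\zz_{o(d_1)}$--module on $\Omega \times D$. Then $V \rtimes (T \times D)$ is an $m$--group. Define a homomorphism $\psi$ from $P$ to this group by sending $d_1$ to the basis vector $\epsilon = (L, 1) \in V$ and every other letter to its image in $T \times D$.

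We check that $\psi$ factors through $Q$. The images of $X$ and $Y$ commute, which takes care of the relators $\theta^n([y_i, B(y_i)])$. Every $\psi(d_i)$ commutes with the image of $L$, so $\psi(\theta^n(z_{j-1}))$ commutes with $\psi(\theta^n(\ell_j))$. Hence $\psi(\theta^n(B(d_j)))$ lies in $T$, and it commutes with $\psi(d_j)$ when $j \ge 2$. For $j = 1$ we have $B(d_1) = \ell_1$, and $\psi(\theta^n(\ell_1))$ commutes with $\epsilon$. As $\theta^n(d_j)$ is a power of $d_j$, all the relators are killed.

Finally, induction shows that $\psi(z_\nu) = \epsilon' d_\nu$, where
$$\epsilon' = (1 - d_\nu) \cdots (1 - d_2)\epsilon \in V.$$
This vector is nonzero and is supported on $\{L\} \times D$. Since $\omega(u)$ moves the coset $L$, it does not fix $\epsilon'$. It commutes with $d_\nu$, so $\psi(\eta(\omega)) \ne 1$.
\end{proof}

\section{A presentation of excess two}\label{finalsection}

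Apply Section~\ref{wordsection} to the group $H$ of Theorem~\ref{seedthm} in the appendix. Let $\Gamma$ be generated by involutions $t_0$ and $t_1$, together with two involutions $t_g$ and $t_g'$ for each letter $g$. We use the abbreviations
$$s = t_0 t_1, \qquad \xi_g = s\, t_g' t_g, \qquad n(g) = (2^N - 1)/o(g).$$
A word in the letters is read in $\Gamma$ by substituting $\xi_g^{n(g)}$ for $g$; the result has even length. The remaining relations of $\Gamma$ are
\begin{gather}
t_1 = s^{(N-1)/2}\, t_0\, s^{-(N-1)/2}, \label{rel1}\\
t_g = \xi_g t_0 \xi_g^{-1}, \qquad t_g' = \xi_g t_1 \xi_g^{-1}, \label{rel2}\\
t_0 = w t_0 w^{-1}, \qquad t_1 = w t_1 w^{-1}. \label{rel3}
\end{gather}
This is an involutory presentation of excess $2$.

Relation~\eqref{rel1} is equivalent to $s^N = 1$. If we regard $\xi_g$ as a new generator and use~\eqref{rel2} to eliminate $t_g$ and $t_g'$, then the definition of $\xi_g$ becomes $\xi_g = s \xi_g s^{-1} \xi_g^{-1}$. Thus $\Gamma$ is generated by $t_0$, $t_1$ and the $\xi_g$, subject to
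\begin{equation}\label{second}
t_0^2 = t_1^2 = s^N = 1, \qquad s \xi_g s^{-1} = \xi_g^2, \qquad [w, t_0] = [w, t_1] = 1.
\end{equation}

\begin{proof}[Proof of Theorem C]
By~\eqref{second}, the order of $\xi_g$ divides $2^N - 1$. The substitution $g \mapsto \xi_g^{n(g)}$ therefore defines a homomorphism $P \to \pi$, under which $\theta$ corresponds to conjugation by $s$. Since $w$ commutes with $s$, Lemma~\ref{peellemma} shows that this homomorphism factors through $Q$. By Lemma~\ref{yeslemma}, $\eta(\omega) = 1$ in $\pi$ whenever $\omega = 1$ in $H$.

Now suppose that $\omega$ survives in a finite $3$--group. By Lemma~\ref{nolemma}, $\eta(\omega)$ is nontrivial in a quotient $\bar Q$ of $Q$ that is an $m$--group. Replacing the kernel by the intersection of its images under the powers of $\theta$, we may assume that $\theta$ acts on $\bar Q$.

Let $D_N = \langle t_0, t_1 \mid t_0^2, t_1^2, s^N \rangle$ be the dihedral group. It acts on $\bar Q \times \bar Q$, with $s$ acting by $(\theta, \theta^{-1})$ and $t_0$ exchanging the factors. Since $n(g) \equiv N/q(g) \bmod o(g)$, the integer $n(g)$ has an inverse $n'(g)$ modulo $o(g)$. Define
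$$\Gamma \to (\bar Q \times \bar Q) \rtimes D_N$$
by sending $t_0$ and $t_1$ to themselves and $\xi_g$ to $(g^{n'(g)}, 1)$. Each letter $g$ is then sent to $(g,1)$, so $w$ is sent to the identity, and all the relations~\eqref{second} hold. The subgroup $\pi$ maps into the $m$--group $(\bar Q \times \bar Q) \rtimes \langle s \rangle$, and $\eta(\omega)$ has nontrivial image.

The word $\eta(\omega)$ is computable from $\omega$. A recursive set separating the two sets in Theorem C would thus give one separating the two sets in Theorem~\ref{seedthm}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Add $h-3$ copies of the relation $t_0 = t_0$ to the presentation of Theorem C. The group is unchanged and the excess becomes $h-1$. If $\hr(K) \le h$ were decidable, then the set of words $\eta$ with $\hr(K(\eta)) \le h$ would be recursive. By Theorem B, it contains every word that is trivial in $\pi$ and no word that survives in an $m$--group. This contradicts Theorem C.
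\end{proof}

\appendix

\section{The word problem and finite $3$--groups}

Results of the following kind go back to Gurevich~\cite{gurevich} for semigroups and to Slobodskoi~\cite{slobodskoi} and Kharlampovich~\cite{kharlampovich} for groups; see also~\cite{bw}. We include a short proof of the form that we need.

\begin{theorem}\label{seedthm}
There is a finitely presented group $H$ for which the words that are trivial in $H$ are recursively inseparable from the words that survive in a finite $3$--group.
\end{theorem}

\begin{proof}
There are recursively inseparable, recursively enumerable sets $S_+$ and $S_-$ of natural numbers. Choose a deterministic Turing machine with halting states $q_+$ and $q_-$ that, on input $n$, halts in state $q_\pm$ exactly when $n \in S_\pm$.

Write its configurations as words $\sharp\, u\, q\, v\, \sharp$, where $q$ is a state, $u$ and $v$ are words in the tape symbols, and $\sharp$ is an end marker. Let $\Box$ be the blank symbol. The machine is described by finitely many rules, of the forms
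$$qa \to a'q', \qquad bqa \to q'ba', \qquad \sharp qa \to \sharp q' \Box a', \qquad q\sharp \to q\Box\sharp,$$
where $q$ is not a halting state. At most one rule applies to a configuration, and no rule decreases length. A rule applied to a configuration, forward or backward, yields a configuration. Let $c_n$ be the initial configuration for input $n$.

Let $\Lambda$ be the associative $\ff_3$--algebra generated by the states, the tape symbols and $\sharp$, with the two sides of each rule set equal and with $q_+ = 0$. Let $I$ be the ideal generated by these generators, so that $\Lambda/I = \ff_3$. If $n \in S_+$, then $c_n = 0$ in $\Lambda$.

Suppose that $n \in S_-$, and that the run from $c_n$ ends in the configuration $c$, of length $j$. Consider the set of configurations whose runs end in $c$. It is closed under applying the rules in either direction. Its members have length at most $j$, and none contains $q_+$. Its characteristic function, extended linearly to the free algebra, therefore descends to $\Lambda/I^{j+1}$. Hence $c_n \ne 0$ in the finite ring $\Lambda/I^{j+1}$.

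The Steinberg group $\St_4(\Lambda)$ has generators $e_{ij}(a)$ for $i \ne j$ and $a \in \Lambda$, and it maps to $\GL_4(\Lambda)$ by sending them to elementary matrices. Krsti\'c and McCool~\cite{km} proved that $\St_n$ of a finitely presented ring is a finitely presented group when $n \ge 4$. Let $H$ be the kernel of $\St_4(\Lambda) \to \GL_4(\ff_3)$. It has finite index, so it too is finitely presented.

The element $e_{12}(c_n)$ lies in $H$. A word $\omega_n$ for it in the generators of $H$ can be computed from $n$, using the Steinberg relation $e_{ik}(aa') = [e_{ij}(a), e_{jk}(a')]$ for distinct indices, followed by Reidemeister-Schreier rewriting. If $n \in S_+$, then $\omega_n = 1$. If $n \in S_-$, then $\omega_n$ has nontrivial image in the kernel of $\GL_4(\Lambda/I^{j+1}) \to \GL_4(\ff_3)$, which is a finite $3$--group.
\end{proof}

\end{document}
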